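# Polluted bootstrap percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bootstrap percolation on $\mathbb Z^d$ with a density $p$ of initially occupied sites and a density $q$ of permanently closed sites. For every threshold $r<d$, a small fixed $q$ does not prevent percolation, however small $p>0$ is. This proves a conjecture of Morris. For $r=d$ we determine the critical pollution density up to a constant factor in every dimension. It is of order $p^d$ for the standard rule and of order $p^d/(\log\frac1p)^{d-1}$ for the modified rule.

## 1. Introduction

Let $d\ge2$. Each site of $\mathbb Z^d$ is independently *closed* with probability $q$, a *seed* with probability $p$, and empty otherwise. Sites that are not closed are *open*. The seeds are occupied at time $0$, occupied sites stay occupied, and closed sites are never occupied. There are two rules with threshold $r$.

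- **Standard rule:** an open site becomes occupied when it has at least $r$ occupied neighbours.
- **Modified rule:** an open site becomes occupied when it has occupied neighbours in at least $r$ of the $d$ coordinate directions.

Let $O$ be the set of eventually occupied sites. Let $\phi=\mathbb P(0\in O)$, and let $\theta\le\phi$ be the probability that $0$ lies in an infinite component of $O$. Both increase with $p$ and decrease with $q$. Throughout, $\ell=\log(1/p)$.

### Previous results

The model is due to Gravner and McDonald [GM]. Morris [M, Conjecture 4.6] conjectured that if $r<d$ and $q$ is small enough, then $\theta>0$ for all $p>0$. The case $r=1$ is site percolation. Gravner and Holroyd [GH] proved the case $r=2$.

For $r=d$ and $p\to0$, the best known bounds are as follows.

| Model | $\phi\to1$ if | $\phi\to0$ if |
|---|---|---|
| standard, $d=2$ | $q\le cp^2$ [GM] | $q\ge Cp^2$ [GM] |
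| modified, $d=2$ | $q\le p^2/(\ell\log^4\ell)$ [GHLS] | $q\ge Cp^2/\ell$ [GHLS] |
| both, $d=3$ | $q=o(p^3/\ell^3)$ [GHS] | $q\ge Cp^3$ (modified [GHS], standard [DYZ]) |
| both, $d\ge4$ | no power law known | $q\ge Cp^d$ [DYZ] |

Precisely, Ding, Yang and Zhuang [DYZ, Theorem 1.4] show that there is $C=C(d)$ such that, for the standard rule with $q\ge Cp^d$, one has $\theta=0$ for small $p$ and $\phi\to0$ as $p\to0$. Whether the factor $\log^4\ell$ can be removed is posed as an open question in [GHLS].

Write $p_c(q)=\inf\{p:\theta>0\}$. A footnote in [DYZ] reports that Gravner, Hartarsky, Holroyd, Sivakoff and Szabó are preparing proofs of Morris's conjecture and of $p_c(q)=q^{1/d+o(1)}$ for $r=d$. I know of no available manuscript. Theorem 1 below overlaps with that announcement, while Theorems 2 and 3 are sharper than what is announced there.

### New results

**Theorem 1.** *Let $r<d$ and $q\le 81^{-d}/2$. For either rule and every $p>0$, we have $\theta\ge1-81^dq$, and almost surely every component of $\mathbb Z^d\setminus O$ is finite.*

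**Theorem 2.** *For the standard rule with $r=d$, there is $c=c(d)>0$ such that $\theta\to1$ as $p\to0$ with $q\le cp^d$.*

**Theorem 3.** *For the modified rule with $r=d$, there are $c,C_0>0$, depending only on $d$, such that the following hold as $p\to0$.*

*(a) If $q\le cp^d/\ell^{d-1}$, then $\theta\to1$.*

*(b) If $q\ge C_0p^d/\ell^{d-1}$, then $\phi\to0$, and $\theta=0$ for small $p$.*

The cases not covered by earlier proofs are $r\ge3$ in Theorem 1, $d\ge3$ in Theorems 2 and 3(b), and every $d\ge2$ in Theorem 3(a). Together with the theorem quoted from [DYZ], we obtain, for $r=d$ and $q\to0$,
$$p_c(q)\asymp q^{1/d}\quad\text{(standard)},\qquad p_c(q)\asymp q^{1/d}\big(\log\tfrac1q\big)^{1-1/d}\quad\text{(modified)}.$$
We do not obtain sharp constants.

We also determine which of the anisotropic models of [B2] survive pollution.

**Corollary 4.** *Let $1\le a_1\le\dots\le a_d$, and use the standard rule with neighbourhood $\{\pm se_i:1\le s\le a_i,\ 1\le i\le d\}$. If $r\le a_1+\dots+a_{d-1}$, then $\inf_{p>0}\theta\to1$ as $q\to0$. Otherwise $\phi\to0$ as $p\to0$, for every fixed $q>0$.*

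### Method

Blanquicett [B1, B2] analyses unpolluted models through the lower-dimensional processes induced on faces. He replaces boxes by *beams*, which are products of an interval with a connected planar set. Their cross-sections are controlled by projecting the seeds to a plane, where they generate a subcritical process.

Our construction resembles his, but projects the obstacles. Locally their planar projection is small, so its complement is connected, and the beam over that complement carries an induced planar process with threshold one. Iterating the construction over scales lowers the threshold by one (Lemma 9). Theorem 1 then follows by induction on the dimension, and it drives the other growth results. No theorem of [B1, B2] is needed.

Several ideas are borrowed:

- Multiscale decompositions of sparse noise are standard; see for example [BBPS].
- Renormalising threshold $d$ to threshold $d-1$, and comparing with the two-neighbour process inside a protected set, come from [GHS].
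- Eliminating closed sites one at a time, and blocking with thin segments in anisotropic bricks, appear for $d=2$ in [GHLS].
- Counting blocking contours goes back to [GM].
- The surface in Section 7 is built as in [DDGHS].

## 2. Conventions

Intervals are integer intervals, a *box* is a product of intervals, and $\mathbf 1=(1,\dots,1)$. Vectors are ordered coordinatewise. Distances are in $\|\cdot\|_\infty$ unless stated otherwise, and connectivity is nearest-neighbour connectivity. The letter $C$ denotes constants depending only on $d$. "With high probability" refers to $p\to0$. A random set is *$k$-dependent* if its restrictions to any two sets at distance greater than $k$ are independent.

We often use the following fact.

$$\text{A site outside a box has at most one neighbour in that box.}\tag{1}$$

A set $F$ is *$r$-saturated outside $Q$* if it contains every $x\notin Q$ that has neighbours in $F$ in at least $r$ coordinate directions. If $Q$ is the closed set, then the final set of the modified rule is the smallest such set containing the seeds.

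## 3. Thresholds below the dimension

**Proposition 5.** *Let $d\ge2$, and let $Q\subset\mathbb Z^d$ be $1$-dependent with $\mathbb P(x\in Q)\le q\le81^{-d}/2$ for all $x$. There is a set $G\subset\mathbb Z^d\setminus Q$, determined by $Q$, with the following properties.*

*(a) Almost surely $G$ is infinite and connected.*

*(b) For each $x$ we have $\mathbb P(x\notin G)\le81^dq$. For $n\ge1$, with probability at least $1-2^{-2^n}$, the (possibly empty) component of $x$ in $\mathbb Z^d\setminus G$ lies within distance $5^n-1$ of $x$.*

*(c) Let $A$ be a Bernoulli set of density $p>0$, independent of $Q$. Almost surely the modified process with threshold $d-1$, closed set $Q$ and seeds $A\setminus Q$ occupies all of $G$.*

Theorem 1 follows by taking $A$ of density $p/(1-q)$. Indeed, lowering the threshold or passing to the standard rule only enlarges $O$.

### 3.1 Holes and cores

Define cells $E(v)=5v+[-2,2]^d$ and enlarged cells $E^+(v)=5v+[-4,4]^d$. Call a box *small* if each side has at most two sites. The empty box is small.

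Put $Q_0=Q$. For $k\ge1$, let the *hole* $D_k(v)$ be the smallest box containing $Q_{k-1}\cap E^+(v)$, and put
$$Q_k=\{v:D_k(v)\text{ is not small}\}.$$

If $v,w$ are at distance at least $2$, then so are $E^+(v),E^+(w)$. Hence each $Q_k$ is $1$-dependent. If $v\in Q_k$, then $E^+(v)$ contains two sites of $Q_{k-1}$ at distance at least $2$. Thus $q_k:=\sup_v\mathbb P(v\in Q_k)$ satisfies $q_k\le81^dq_{k-1}^2$, and so
$$81^dq_k\le(81^dq)^{2^k}.\tag{2}$$

Holes are compatible in the following sense. For $v,w\notin Q_k$,
$$\text{if }D_k(w)\text{ has a site within distance }1\text{ of }E(v),\text{ then }D_k(w)\subset D_k(v).\tag{3}$$
Indeed, $D_k(w)$ is small, so it lies in $E^+(v)$. Therefore $Q_{k-1}\cap E^+(w)\subset Q_{k-1}\cap E^+(v)$.

Let $\Lambda_k(v)$ be the cube of side $5^k$ centred at $5^kv$. For $v\notin Q_k$ define the *core* $K_k(v)\subset\Lambda_k(v)\setminus Q$ by
$$K_0(v)=\{v\},\qquad K_k(v)=\bigcup_{u\in E(v)\setminus D_k(v)}K_{k-1}(u).$$
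Let $G$ be the set of sites that lie in a core at every level $k\ge0$.

**Lemma 6.** *Let $j\ge2$, let $S\subset\mathbb Z^j$ be connected, and let $D(v)$ be a small box for each $v\in S$. Then $\bigcup_{v\in S}\big((5v+[-2,2]^j)\setminus D(v)\big)$ is connected.*

*Proof.* In the cell of $v$, choose a site $t$ none of whose coordinates lies in the corresponding projection of $D(v)$. Every other site $x$ of the cell outside $D(v)$ has a neighbour outside $D(v)$ that is closer to $t$ in $\|\cdot\|_1$. If $x$ and $t$ differ in at least two coordinates, this follows from (1). Otherwise the neighbour towards $t$ shares a coordinate with $t$. So each cell minus its box is connected.

For two adjacent cells, fix a coordinate transverse to the direction joining them. One of its five values avoids the projections of both boxes. A line through both cells with this value joins them. ∎

By induction on $k$, the union of the cores over any connected subset of $\mathbb Z^d\setminus Q_k$ is connected.

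**Lemma 7.** *Let $H_k=\bigcup_{v\notin Q_k}(\Lambda_k(v)\setminus K_k(v))$. The projection of a connected subset of $H_k$ to any axis has fewer than $5^k$ sites.*

*Proof.* We have $H_0=\emptyset$. For $k\ge1$, each site of $H_k$ lies in $H_{k-1}$ or in a *hole cube*, meaning a cube $\Lambda_{k-1}(u)$ with $u\in E(v)\cap D_k(v)$ and $v\notin Q_k$.

Suppose a path in $H_k$ makes consecutive visits to hole cubes with indices $u,u'$. In between it lies in $H_{k-1}$, so $\|u-u'\|_\infty\le1$ by induction. Applying (3) in both directions shows that the two holes coincide.

Hence all the hole cubes met by a connected subset of $H_k$ have indices in one small box. If there are any, the rest of the set is within distance $5^{k-1}$ of them. In either case each projection has at most $4\cdot5^{k-1}$ sites. ∎

*Proof of Proposition 5(a) and (b).* Let $\mathcal E_n(x)$ be the event that $D_k(v)=\emptyset$ for all $k>n$ and all $v$ such that $\Lambda_k(v)$ meets $x+[-5^n,5^n]^d$. There are at most $2^d$ such $v$ for each $k$. By (2),
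$$\mathbb P(\mathcal E_n(x)^c)\le18^d\sum_{k\ge n}q_k\le(81^dq)^{2^n}.$$

On $\mathcal E_n(x)$, every $\Lambda_n(u)$ meeting $x+[-5^n,5^n]^d$ has $u\notin Q_n$ and $G\cap\Lambda_n(u)=K_n(u)$. The case $n=0$ gives the first claim in (b), and Lemma 7 gives the second. By Borel–Cantelli, almost surely $G\cap\Lambda_n(0)=K_n(0)$ for all large $n$. These sets are connected and their sizes tend to infinity, which proves (a). ∎

### 3.2 The rule reproduces itself at every scale

Let $F_0$ be the final set in Proposition 5(c). For $k\ge1$ put
$$F_k=\{v\notin Q_k:K_k(v)\subset F_0\}=\{v\notin Q_k:E(v)\setminus D_k(v)\subset F_{k-1}\}.$$
If $v\notin Q_k$ and $w\in F_k$ is a neighbour of $v$, then (3) shows that
$$\text{every site of }E(w)\setminus D_k(v)\text{ adjacent to }E(v)\text{ lies in }F_{k-1}.\tag{4}$$

**Lemma 8.** *$F_k$ is $(d-1)$-saturated outside $Q_k$.*

*Proof.* This holds for $k=0$. Let $k\ge1$ and $v\notin Q_k$. By symmetry, assume $v-e_i\in F_k$ for all $i<d$. Write $D=D_k(v)$. Choose a value $t$ of the last coordinate in $E(v)$ that avoids the projection of $D$.

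We show that each $u\in E(v)\setminus D$ lies in $F_{k-1}$, by induction on $u_1+\dots+u_{d-1}+|u_d-t|$. The *predecessors* of $u$ are the sites $u-e_i$ for $i<d$ and, if $u_d\ne t$, the neighbour of $u$ towards height $t$. Every predecessor outside $D$ lies in $F_{k-1}$, by induction or by (4).

If $u_d=t$, none of the $d-1$ predecessors lies in $D$. Otherwise at most one of the $d$ predecessors does, by (1). Since $u\notin Q_{k-1}$, saturation at level $k-1$ gives $u\in F_{k-1}$. ∎

### 3.3 Beams lower the threshold

Write $x=(y(x),z(x))\in\mathbb Z^{d-2}\times\mathbb Z^2$. A *plane* is a set $\{y\}\times\mathbb Z^2$. For $k\ge1$ and $v\notin Q_k$ define the *beam*
$$\beta_k(v)=\{u\in E(v):z(u)\notin z(D_k(v))\}.$$
It is the product of a cube with a connected planar set of at least $21$ sites. Define iterated beams by
$$T_0(v)=\{v\},\qquad T_k(v)=\bigcup_{u\in\beta_k(v)}T_{k-1}(u)\subset K_k(v),$$
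and put $T_k(S)=\bigcup_{v\in S}T_k(v)$. Each of the $5^{k(d-2)}$ planes meeting $\Lambda_k(v)$ meets $T_k(v)$ in at least $21^k$ sites. We call these intersections the *sheets* of $v$.

**Lemma 9.** *Let $S\subset\mathbb Z^d\setminus Q_k$ be a connected subset of a plane, with $v-e_i\in F_k$ for all $v\in S$ and $i\le d-2$. If every plane meeting $T_k(S)$ meets $T_k(S)\cap F_0$, then $S\subset F_k$.*

*Proof.* For $k=0$, each site of $S$ needs only one occupied neighbour within the plane. Occupation therefore spreads through $S$ from a single site.

Let $k\ge1$. Split the cells $E(v)$, $v\in S$, into layers according to the value $a$ of $y$. We show by induction on the coordinate sum of $a$ that layer $a$ of each $E(v)\setminus D_k(v)$ lies in $F_{k-1}$. Let $u$ be in layer $a$ of $E(v)$ and let $i\le d-2$. By this induction hypothesis and (4),
$$u-e_i\notin D_k(v)\quad\Longrightarrow\quad u-e_i\in F_{k-1}.\tag{5}$$

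Let $S_a$ be layer $a$ of $\bigcup_{v\in S}\beta_k(v)$. It avoids $Q_{k-1}$, and it is connected by Lemma 6 with $j=2$. If $u\in S_a$, then $z(u-e_i)=z(u)$, so (5) gives $u-e_i\in F_{k-1}$ for all $i\le d-2$. A plane meeting $T_{k-1}(S_a)$ has the same intersection with this set as with $T_k(S)$. The lemma at level $k-1$ therefore gives $S_a\subset F_{k-1}$.

It remains to fill the rest of layer $a$ of $E(v)\setminus D_k(v)$. Choose $t\in z(E(v))$ with both coordinates outside the corresponding projections of $D_k(v)$, and induct on $\|z(u)-t\|_1$. A remaining site $u$ has $z(u)\in z(D_k(v))$, so $z(u)$ differs from $t$ in both coordinates. Consider its two neighbours towards $t$ and its $d-2$ neighbours $u-e_i$. By (1), at most one of these lies in $D_k(v)$. The others lie in $F_{k-1}$, by induction and (5). Lemma 8 gives $u\in F_{k-1}$. ∎

*Proof of Proposition 5(c).* We use induction on $d$. Couple $A\supset A_1\cup A_2$, where $A_1,A_2$ are independent Bernoulli sets of density $p/2$, independent of $Q$.

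Fix $n$. Let $Q'$ consist of $Q_n$ together with all $v\notin Q_n$ that have a sheet disjoint from $A_1$, for some choice of the two coordinates serving as $z$. Then
$$\mathbb P(v\in Q')\le\varepsilon_n:=q_n+d^2\,5^{n(d-2)}(1-p/2)^{21^n},$$
and $\varepsilon_n\to0$. The event $\{v\in Q'\}$ depends only on $Q$ and $A_1$ within distance $4(1+5+\dots+5^{n-1})=5^n-1$ of $5^nv$. So $Q'$ is $1$-dependent. By Lemma 9 with $S=\{v\}$, and by symmetry, $F_n$ is $(d-2)$-saturated outside $Q'$.

If $d=2$, this means that $F_n\supset\mathbb Z^2\setminus Q'$, so $\mathbb P(0\notin F_n)\le\varepsilon_n$.

If $d\ge3$, let $A'=\{v:\Lambda_n(v)\subset A_2\}$. This is a Bernoulli set of positive density, independent of $Q'$, and $A'\setminus Q'\subset F_n$. Restrict $F_n$, $Q'$ and $A'$ to $\mathbb Z^{d-1}\times\{0\}$. The proposition in dimension $d-1$ gives $\mathbb P(0\notin F_n)\le81^{d-1}\varepsilon_n$ for large $n$.

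In both cases, almost surely $0\in F_n$ for infinitely many $n$. For these $n$ we have $G\cap\Lambda_n(0)\subset K_n(0)\subset F_0$. Hence $G\subset F_0$. ∎

*Proof of Corollary 4.* Write the seeds as $A\setminus Q$, with $A$ independent of the closed set $Q$.

Suppose $r\le a_1+\dots+a_{d-1}$, and tile $\mathbb Z^d$ by cubes of side $a_d$. Consider a cube with no closed site and with fully occupied neighbouring cubes in $d-1$ directions. Sweeping away from these neighbours occupies it, since each site in turn sees at least $a_1+\dots+a_{d-1}$ occupied sites. Now apply Proposition 5, with the cubes meeting $Q$ as the closed set and the cubes contained in $A$ as the Bernoulli set.

Suppose instead that $r>a_1+\dots+a_{d-1}$. Almost surely the origin lies in a beam $[0,a_d]^{d-1}\times[-n,n']$ whose first and last $a_d$ layers are closed. Each open site of this beam has at most $a_1+\dots+a_{d-1}$ neighbours outside it. So the beam is never entered if it has no seed. For fixed $q$, the shortest such beam has no seed with high probability. ∎

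## 4. From threshold $d$ to threshold $d-1$

In Sections 4–6 we have $r=d$. By monotonicity we take $q$ equal to the upper bound in Theorem 2 or 3(a), with $c\le1$.

We also *sprinkle*: each open site is additionally made occupied with probability $p$, independently. The result is dominated by the model with parameters $(2p,q)$. After adjusting $c$, it therefore suffices to prove $\theta\to1$ for the sprinkled model. In these sections $O$ and $\theta$ refer to the sprinkled model, while "seed" means an original seed.

Call a box *generic* if any two of its closed sites differ by at least $2$ in every coordinate. A cube of side at most $\ell^3/p$ fails to be generic with probability at most $Cq^2(\ell^3/p)^{2d-1}=o(1)$. The open sites of a generic box with all sides at least $2$ are connected, because each cube of side $2$ contains at most one closed site.

Given $L\ge2$, define *blocks* $B(v)=Lv+[1,L]^d$. Let $B^{(j)}(v)$ be the union of the blocks $B(w)$ with $\|w-v\|_\infty\le j$. Call $v$ *filled* if every open site of $B(v)$ lies in $O$.

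**Lemma 10.** *Let $\Sigma\ni0$ be a finite subset of $\mathbb Z^d$, and let $F=\{v:\text{all of }v+\Sigma\text{ is filled}\}$. Let $Q'$ be a $k$-dependent set determined by the closed sites and the seeds, with $\mathbb P(v\in Q')\le\varepsilon\le(81k)^{-d}/2$. Suppose that $F$ is $(d-1)$-saturated outside $Q'$, and that $B^{(1)}(v)$ is generic for all $v\notin Q'$. Then*
$$\theta\ge1-q-(81k)^d\varepsilon.$$
*Moreover, almost surely there is an infinite set $G'$ of filled indices such that the open sites of their blocks form a connected set. For each $v$ and $n\ge1$, with probability at least $1-2^{-2^n}$, the component of $v$ in $\mathbb Z^d\setminus G'$ lies within distance $k5^n$ of $v$.*

*Proof.* For each $v$, and each site $x$ of the blocks indexed by $v+\Sigma$, toss an independent coin with success probability $p/|\Sigma|$. Each site has $|\Sigma|$ coins, so we may assume that every open site with a successful coin is sprinkled. The indices $v$ all of whose coins succeed form a Bernoulli subset of $F$. It has positive density and is independent of $Q'$.

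Group the indices into cubes $kw+[0,k)^d$. The groups meeting $Q'$ form a $1$-dependent set $Q''$ with marginals at most $k^d\varepsilon$. Sweeping through a group shows that the set of groups contained in $F$ is $(d-1)$-saturated outside $Q''$.

Apply Proposition 5, and let $G'$ be the union of the groups in the resulting set $G$. Then $G'$ is an infinite connected subset of $F\setminus Q'$. By genericity, the open sites of its blocks are connected. The bounds follow from Proposition 5(b). ∎

We will use the following estimate, valid for small $p$:
$$\sum_{g\ge1}(1-p)^{g-1}e^{pg/2}\le\frac{e^p}{e^{p/2}-1}\le\frac3p.\tag{6}$$

## 5. The standard rule: proof of Theorem 2

Take $L=\lceil\ell^2/p\rceil$ and write sites as $(y,t)\in\mathbb Z^{d-1}\times\mathbb Z$. Consider the *tube* $[1,2L]^{d-1}\times[1,3L]$. A *column* is a set $\{y\}\times[1,3L]$. The *wall columns* are those for which one coordinate of $y$ is $0$ and the others lie in $[1,2L]$.

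A site $(y,t)$ of the tube is a *defect* if it, or one of the sites $(y-e_i,t)$ with $i<d$, is closed. An *upward chain* is a sequence of defects $(y^1,t_1),\dots,(y^k,t_k)$ such that
$$y^1\le\dots\le y^k,\qquad 0=t_0<t_1<\dots<t_k,$$
and none of the segments $\{y^j\}\times(t_{j-1},t_j)$ contains a seed. Its *reach* is $t_k$. Downward chains and their reach are defined by the reflection $t\mapsto3L+1-t$.

Call the tube *good* if:

- $[0,2L]^{d-1}\times[1,3L]$ is generic;
- every column of the tube has a seed at a height in $[L+1,2L]$;
- no chain has reach greater than $L$.

**Lemma 11.** *If $c$ is small enough, the tube is good with high probability.*

*Proof.* The first two conditions fail with probability at most $o(1)+(2L)^{d-1}e^{-pL}=o(1)$.

The requirements on a given chain concern distinct heights. They therefore hold with probability at most $(dq)^k\prod_j(1-p)^{g_j-1}$, where $g_j=t_j-t_{j-1}$. Since $k\le3L$, the number of choices of $y^1\le\dots\le y^k$ is
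$$\binom{2L+k-1}{k}^{d-1}\le\Big(\frac{(5L)^k}{k!}\Big)^{d-1}.$$

Put $\alpha=(3dq/p)^{1/(d-1)}=(3dc)^{1/(d-1)}p$. Bound the indicator of $t_k>L$ by $e^{p(t_k-L)/2}$, and use (6). The expected number of upward chains of reach greater than $L$ is then at most
$$e^{-pL/2}\sum_{k\ge1}\Big(\frac{(5L\alpha)^k}{k!}\Big)^{d-1}\le\exp\big(-pL/2+5(d-1)L\alpha\big).$$
For small $c$ this is at most $e^{-pL/4}=o(1)$. Downward chains are symmetric. ∎

**Lemma 12.** *If the tube is good and all open sites of its wall columns lie in $O$, then all open sites of $[1,2L]^{d-1}\times[L+1,2L]$ lie in $O$.*

*Proof.* Let $a(y)$ be the largest final height of an upward chain with $y^k\le y$, or $0$ if there is none. Let $b(y)$ be the smallest final height of a downward chain with $y^k\le y$, or $3L+1$ if there is none. The interval $I(y)=(a(y),b(y))$ contains $[L+1,2L]$ and shrinks as $y$ increases.

We show by induction on $y$ that the open sites of $\{y\}\times I(y)$ lie in $O$. By induction and the assumption on the walls, each non-defect site of this segment has its $d-1$ neighbours $(y-e_i,t)$ in $O$. So any subsegment with a seed and no defect lies in $O$. If the segment has no defect, we are done.

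Otherwise, by genericity, it has exactly one defect $(y,t)$, caused by exactly one closed site. The segment $\{y\}\times(a(y),t)$ contains a seed. If it did not, we could append $(y,t)$ to the (possibly empty) chain defining $a(y)$, contradicting maximality. Likewise $\{y\}\times(t,b(y))$ contains a seed. So both segments are nonempty and lie in $O$. If $(y,t)$ is open, it now has $(d-2)+2$ neighbours in $O$, and so lies in $O$. ∎

We restate Lemma 12 in terms of blocks. For a direction $j$ and signs $\sigma=(\sigma_i)_{i\ne j}$, let
$$W_{j,\sigma}=\{w:|w_j|\le1,\ \sigma_iw_i\in\{0,1,2\}\text{ for all }i\ne j,\text{ with exactly one of these equal to }2\}.$$
Call an index $x$ *regular* if $B^{(2)}(x)$ is generic and, for every $(j,\sigma)$, the correspondingly oriented tube is good. This is the tube formed by the blocks $x-w$ with $|w_j|\le1$ and $\sigma_iw_i\in\{0,1\}$. Lemma 12 gives
$$x\text{ regular and all of }x-W_{j,\sigma}\text{ filled}\quad\Longrightarrow\quad x\text{ filled}.\tag{7}$$

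This rule loses one block at each end of the tube. The following shape absorbs the loss. Let $\Sigma$ be $[-2,2]^d$ with its $2^d$ corners removed, and define $F$ as in Lemma 10. Let $Q'$ be the set of indices within distance $2$ of an irregular index. It is $8$-dependent, with marginals $o(1)$. By Lemma 10, it remains to show that $F$ is $(d-1)$-saturated outside $Q'$.

By symmetry, suppose that $0\notin Q'$ and that $\Sigma-e_i$ is filled for each $i<d$. An index $x\in\Sigma$ is then filled unless $x+e_i\notin\Sigma$ for all $i<d$. The exceptions are of two types.

1. $x=(2,\dots,2,t)$ with $|t|\le1$. Use (7) with $j=d$ and all signs positive. Each $x'\in x-W_{d,\sigma}$ lies in $[-2,2]^d$ and has $x'_i=0$ for some $i<d$. Thus $x'+e_i\in\Sigma$, so $x'$ is filled. Hence $x$ is filled.

2. $x_j=1$ for one $j<d$, $x_i=2$ for the other $i<d$, and $x_d=\pm2$. Use (7) with this $j$ and with $\sigma_i$ the sign of $x_i$. Each $x'\in x-W_{j,\sigma}$ lies in $[-2,2]^d$ and has a zero coordinate. It therefore lies in $\Sigma$ and is not of type 2, so it is already filled. Hence $x$ is filled.

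Thus $0\in F$, and Theorem 2 follows. ∎

## 6. The modified rule: proof of Theorem 3(a)

Here $q=cp^d/\ell^{d-1}$. Put $M=\lceil8d\ell/p\rceil$. Call a box *well seeded* if each axis-parallel segment of $\lfloor M/3\rfloor$ sites in it contains a seed. By a union bound, a cube of side at most $\ell^3/p$ is well seeded with high probability.

For $e\in\{\pm e_1,\dots,\pm e_d\}$, let $\rho_e(u)$ be the least $s\ge1$ such that $u+se$ is a seed. Put $R(u)=\sum_e\rho_e(u)$. If $u^1,\dots,u^k$ differ pairwise in every coordinate, then
$$\mathbb P\Big(\text{all }u^j\text{ are closed and }\sum_jR(u^j)\ge g\Big)\le(3q)^ke^{-pg/(4d)}.\tag{8}$$
To see this, note that the rays avoid the sites $u^j$, so they are independent of the states of those sites. For fixed $e$, the $\rho_e(u^j)$ are independent, and $\mathbb E\,e^{p\rho_e/2}\le3$ by (6). Hölder's inequality over the $2d$ directions gives $\mathbb E\exp\big(\frac p{4d}\sum_jR(u^j)\big)\le3^k$. Markov's inequality now gives (8).

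### 6.1 Dimensions $d\ge3$

For $J\in\{d-1,d\}$ and distinct closed sites $u,v$, write $u\to_Jv$ if $v_i\le u_i+R(u)$ for all $i\le J$. A *$J$-cycle* is a directed cycle $u^1,\dots,u^k$ of this relation, with $k\ge2$ distinct sites.

The increments $\Delta^j=u^{j+1}-u^j$ around a cycle sum to zero. Hence $\sum_j|\Delta^j_i|\le2\sum_jR(u^j)$ for each $i\le J$. Apply (8) with $g=\frac1{2d}\sum_j\sum_{i\le J}|\Delta_i^j|$, and sum over $u^1,\Delta^1,\dots,\Delta^{k-1}$. The probability that a cube of side $N$ is generic and contains a $J$-cycle is at most
$$3qN^d\sum_{k\ge2}\big(CqN^{d-J}p^{-J}\big)^{k-1}.\tag{9}$$

Use blocks of side $L=M$. Call $v$ *regular* if:

1. $B^{(1)}(v)$ is generic and well seeded, and no closed site outside $B(v)$ is adjacent to $B(v)$;
2. $u+[-R(u),R(u)]^d\subset B(v)$ for every closed $u\in B(v)$;
3. $B(v)$ contains no $(d-1)$-cycle.

Regularity is determined by $B^{(1)}(v)$. Condition 1 fails with probability $o(1)$. By (8), condition 2 fails with probability at most $CqM^{d-1}/p\le Cc$. By (9), condition 3 fails with probability at most $o(1)+Cc^2\ell^{3-d}$. So the irregular indices form a $2$-dependent set with marginals at most $Cc+o(1)$.

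**Lemma 13.** *A regular index with filled neighbours in $d-1$ directions is filled.*

*Proof.* By symmetry, let the block be $[1,M]^d$ and let the filled neighbours be $-e_1,\dots,-e_{d-1}$. Let $\pi$ delete the last coordinate. Call $y$ *complete* if all open sites of the column $\{y\}\times[1,M]$ lie in $O$. The columns just outside the block on its $d-1$ lower sides are complete and have no closed site. Since every column has a seed, we have:

(∗) If the columns $y-e_i$, $i<d$, are complete, and neither they nor column $y$ contain a closed site, then $y$ is complete.

For a closed site $u$ of the block put $\bar u=\pi(u)+R(u)\mathbf 1$, and write $\to$ for $\to_{d-1}$. By condition 3, we can order the closed sites so that $v$ precedes $u$ whenever $u\to v$. We prove in this order that every column $y\le\bar u$ of the block is complete.

Fix $u$ and let $P=\{y:\pi(u)\le y\le\bar u\}$. First treat the columns $y\le\bar u$ outside $P$, in increasing order. Suppose one of the columns $y$, $y-e_i$ contains a closed site $v$. Then $v\ne u$, $u\to v$ and $y\le\bar v$, so $y$ is already complete. Otherwise (∗) applies.

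No closed $v\ne u$ in the block satisfies $\pi(u)-\mathbf 1\le\pi(v)\le\bar u$, since that would give $u\to v\to u$. So $u$ is the only closed site of $P\times[1,M]$, and all sites just outside this box on its $d-1$ lower sides lie in $O$.

Let $t=u_d$. Let $I$ be the longer of $[1,t)$ and $(t,M]$, and let $I'$ be the other. We fill the box in three steps.

- The set $P\times I$ fills column by column, because the block is well seeded.
- Each site of $P\times\{t\}$ now has a neighbour in $O$ in direction $d$. For $i<d$, the sites $u+se_i$ with $1\le s\le R(u)$ have neighbours in $O$ in all directions other than $i$. They include a seed, so they all lie in $O$. The remaining open sites of this layer are not adjacent to $u$, and they fill in increasing order.
- The segment $\{\pi(u)\}\times I'$ contains a seed by condition 2, so it fills. The other columns of $P\times I'$ then fill in increasing order, each starting from its occupied site at height $t$.

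This completes the induction. Finally, take all columns of the block in increasing order. Each either satisfies $y\le\bar v$ for some closed $v$ or is covered by (∗). ∎

For small $c$, Lemma 10 now applies with $\Sigma=\{0\}$ and $k=2$. It gives $\theta\ge1-Cc-o(1)$. To obtain $\theta\to1$ with $c$ fixed, we remove the finite holes.

**Lemma 14.** *Let $\Gamma$ be a finite component of the set of open sites outside $O$. If $\Gamma$ and its neighbours lie in a generic box, then that box contains a $d$-cycle.*

*Proof.* Let $S$ be the set of closed $u$ such that $u+e_i\in\Gamma$ for some $i$. Each $x\in\Gamma$ has a direction in which both neighbours are closed or in $\Gamma$. Stepping downwards repeatedly, we find $v\in S$ with $v\le x$. In particular $S\neq\emptyset$.

Take $u\in S$ and a maximal run $u+e_i,\dots,u+se_i=x$ in $\Gamma$. The run has no seed, so $s<R(u)$. By genericity $x+e_i$ is open, so it lies in $O$. Hence for some $j\ne i$ the site $x-e_j$ is closed or in $\Gamma$. In either case there is $v\in S$ with $v\le x-e_j$. Then $v\ne u$ and $u\to_dv$.

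Every site of the finite set $S$ thus has an out-neighbour in $S$, so there is a cycle. ∎

Fix $n$ and put $m=2\cdot5^n+1$. By Lemma 10, with probability at least $1-(2m+1)^d2^{-2^n}$, the component in $\mathbb Z^d\setminus G'$ of each $v\in[-m,m]^d$ stays within distance $m-1$ of $v$. On this event $G'$ meets $[-m,m]^d$. Also, each component of open unoccupied sites meeting $B^{(m)}(0)$ lies, together with its neighbours, in $B^{(2m)}(0)$.

With high probability $B^{(2m)}(0)$ is generic and has no $d$-cycle, because (9) with $J=d$ is $O_n(\ell^{2-d})$. By Lemma 14, all open sites of $B^{(m)}(0)$ then lie in $O$. They are connected and meet the infinite cluster. Hence
$$\liminf_{p\to0}\theta\ge1-(2m+1)^d2^{-2^n}.$$
Letting $n\to\infty$ proves Theorem 3(a) for $d\ge3$.

### 6.2 Dimension two

Use blocks of side $L=\lceil\ell^{1/2}\rceil M$. For $\Delta\in\mathbb Z^2$ put
$$g_1(\Delta)=\max_i|\Delta_i|,\qquad g_2(\Delta)=\min_i|\Delta_i|,\qquad g_j(\Delta)=0\quad(j\ge3).$$
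Closed sites $u,u'$ form a *$j$-link* if
$$\|u'-u\|_\infty\le(j+1)M\qquad\text{and}\qquad g_j(u'-u)\le R(u)+R(u').$$
A *$\tau$-sequence of length $n\ge1$* consists of distinct closed sites $u^0,\dots,u^n$ and integers $j_1,\dots,j_n\ge1$, such that each $(u^{i-1},u^i)$ is a $j_i$-link and $\sum_i(j_i-2)\le\tau$.

Call $v$ *regular* if:

- $B^{(2)}(v)$ is generic and well seeded;
- $B^{(1)}(v)$ contains no $(-3)$-sequence;
- $B^{(1)}(v)$ contains no $12$-sequence of length at least $\ell^{1/4}$.

Regularity is determined by $B^{(2)}(v)$.

**Lemma 15.** *If $c$ is small enough, $v$ is regular with high probability.*

*Proof.* Put $w_j=3q\sum_{\|\Delta\|_\infty\le(j+1)M}e^{-pg_j(\Delta)/16}$. Then
$$w_1\le\frac{Cq}{p^2}\le \frac{Cc}{\ell},\qquad w_2\le\frac{CqM}p\le Cc,\qquad w_j\le Cqj^2M^2\le Ccj^2\ell\quad(j\ge3).$$
So $\sum_jw_j\ell^{2-j}\le1/2$ for small $c$ and $p$.

In a sequence we have $\sum_iR(u^i)\ge\frac12\sum_ig_{j_i}(u^i-u^{i-1})$. By (8), the probability that $B^{(1)}(v)$ is generic and contains a $\tau$-sequence of length $n$ is at most
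$$3q(3L)^2\,\ell^{\tau}\Big(\sum_jw_j\ell^{2-j}\Big)^n\le C\ell^{2+\tau}2^{-n}.$$
The sum over $n\ge1$ with $\tau=-3$ is $o(1)$. So is the sum over $n\ge\ell^{1/4}$ with $\tau=12$. ∎

**Lemma 16.** *A regular index $v$ with a filled neighbour $v'$ is filled.*

*Proof.* The open sites of $B(v')$ lie in one component $\mathcal C$ of $O$. Suppose $v$ is not filled. The open sites of $B(v)\cup B(v')$ are connected, so some open $x\in B(v)\setminus\mathcal C$ is adjacent to $\mathcal C$.

Orient the dual edges bounding $\mathcal C$ so that $\mathcal C$ is on the left. Join them into contours, turning right wherever four meet. After rounding corners, the contours are simple curves. Let $\gamma$ be the contour through an edge separating $x$ from $\mathcal C$.

The sites immediately to the right of $\gamma$ are outside $O$, so they are not seeds. In particular, straight pieces of $\gamma$ in $B^{(1)}(v)$ have length less than $M$. A site around which $\gamma$ turns right has neighbours in $O$ in both directions, so it is closed. Since $x$ is open, $\gamma$ is not the unit square around a closed site. It therefore turns right at most twice around any given site, and two such turns are consecutive.

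Consider a piece of $\gamma$ in $B^{(1)}(v)$ from its last right turn around a closed site $u$ to its next right turn, around $u'\ne u$. Suppose the piece has $j$ left turns and sides of lengths $s_0,\dots,s_j$. Genericity excludes $j=0$. The first and last sides run along seedless rays from $u$ and $u'$, so $s_0\le R(u)$ and $s_j\le R(u')$. Up to rotation,
$$u'-u=(s_0,s_1)\quad\text{if }j=1,\qquad u'-u=(s_0-s_2,\,s_1+1)\quad\text{if }j=2.$$
In all cases $\|u'-u\|_\infty\le(j+1)M$. Thus $(u,u')$ is a $j$-link.

Let $U\subset\mathbb R^2$ be the square centred at $x$ with half-side $\lfloor L/3\rfloor$. There are two cases.

*The contour stays inside $U$.* Then it is a closed curve. Since $\mathcal C$ does not fit in $U$, it lies outside $\gamma$. So $\gamma$ is clockwise and has four more right turns than left turns. If it turns around $n$ closed sites, then $n\ge2$ and there are at most $2n-4$ left turns. Deleting one of the $n$ links leaves a $(-3)$-sequence, a contradiction.

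*The contour leaves $U$.* Follow it in both directions from the edge at $x$ until it first meets $\partial U$. This gives an arc of length at least $L/2$. Closing the arc along $\partial U$ adds at most six corners, so its left turns outnumber its right turns by at most $10$.

Let $u^0,\dots,u^n$ be the closed sites around which the arc turns. It has at most $2(n+1)$ right turns and at most $2n+12$ left turns. It also has at least $L/(2M)\ge\ell^{1/2}/2$ sides, so $n\ge\ell^{1/4}$ for small $p$. These sites form a $12$-sequence, again a contradiction. ∎

Lemma 10, with $\Sigma=\{0\}$ and $k=4$, gives $\theta\to1$. This completes the proof of Theorem 3(a). ∎

## 7. The modified rule: proof of Theorem 3(b)

By monotonicity, take $q=C_0p^d/\ell^{d-1}$. We may assume that the seeds lie in a Bernoulli set $A$ of density $2p$ that is independent of the closed set. We will build a wall that resists occupation from both sides.

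Let $\langle S\rangle$ be the closure of $S$ under the unpolluted standard rule with threshold $2$. Call $S$ *sparse* if no $d+1$ of its sites have $\|\cdot\|_1$-diameter at most $4d$. The next lemma uses the rectangles process of [AL].

**Lemma 17.** *If $S$ is sparse, then each component of $\langle S\rangle$ has $\|\cdot\|_1$-diameter at most $2d-2$, and each site of $\langle S\rangle$ is within $\|\cdot\|_1$-distance $2d-2$ of $S$.*

*Proof.* It suffices to treat finite $S$. Start with the partition into singletons, and repeatedly merge two parts whose bounding boxes are at $\|\cdot\|_1$-distance at most $2$. A part with $k$ sites has a bounding box of $\|\cdot\|_1$-diameter at most $2(k-1)$. The first part with more than $d$ sites would have at most $2d$ sites, contradicting sparseness. So all parts have at most $d$ sites. The final boxes are at mutual $\|\cdot\|_1$-distance at least $3$, so their union contains $\langle S\rangle$. ∎

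### 7.1 Good bricks

For a small $\delta\in(0,1)$, put $N_1=\lfloor\delta/p\rfloor$ and $N_i=\lfloor\delta\ell/p\rfloor$ for $i\ge2$. In this section $B(v)$ denotes the *brick* $\prod_i(N_iv_i+[0,N_i))$.

The *cross* of a site $x$ is the union over $i$ of its *arms* $\{x+se_i:|s|\le2(d+1)N_i\}$. Call $x$ *clear* if no site of $A$ is within $\|\cdot\|_1$-distance $2d$ of its cross. Call $B(v)$ *good* if:

1. it contains sites $a(v)\le u(v)\le b(v)$ on a common line in direction $e_1$, with $u(v)$ closed and with $a(v)$ and $b(v)$ clear;
2. none of its sites has more than $d$ sites of $A$ within $\|\cdot\|_1$-distance $4d$.

Condition 2 fails with probability $O((\ell/p)^dp^{d+1})=o(1)$. We check condition 1 in three steps.

- The middle third of the brick in direction $e_1$ contains a closed site, except with probability at most $e^{-C_0\delta^d/5}$. Condition on the closed set and choose such a site $u$.
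- The $2d$-neighbourhood of $\{u+se_1:|s|\le(2d+3)N_1\}$ misses $A$, except with probability at most $C\delta$.
- On each side of $u$, choose at least $N_1/C$ sites of the brick on this line, spaced $4d+1$ apart. For each chosen site, consider the $2d$-neighbourhood of its arms in directions $2,\dots,d$. For sites on the same side these sets are disjoint. Each misses $A$ with probability at least $(1-2p)^{C\delta\ell/p}\ge p^{1/2}$, if $\delta$ is small. So with high probability at least one on each side misses $A$.

Call $v$ *bad* if one of the bricks $B(v+t\mathbf 1)$, $0\le t\le3$, is not good. Given $\varepsilon>0$, we can choose $\delta$ and then $C_0$ so that $\mathbb P(v\text{ is bad})\le\varepsilon$ for small $p$. The range of dependence is bounded in terms of $d$. Hence there is $\kappa=\kappa(d)$ such that any $j$ distinct indices are all bad with probability at most $\varepsilon^{j/\kappa}$. Fix $\varepsilon$ so that
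$$\eta:=\varepsilon^{1/(\kappa(d+1))}\le\frac1{4d+2}.$$

### 7.2 A subcritical closure

Let $h(v)=\sum_iv_i$. Let $\mathcal D$ be the set of indices reachable from $\{h\le0\}$ by the following steps:

- the steps $-e_i$ and $\mathbf 1-(d+1)e_i$, which are always allowed and lower $h$ by $1$;
- the step $\mathbf 1$, which is allowed only from a bad index and raises $h$ by $d$.

A self-avoiding path of $n$ steps from $\{h\le0\}$ to $v$ uses at least $(n+h(v))/(d+1)$ steps of the second kind. For $h(v)\ge1$ this gives
$$\mathbb P(v\in\mathcal D)\le\sum_{n\ge1}(2d+1)^n\eta^{n+h(v)}\le2^{-h(v)}.\tag{10}$$

Thus $\lambda(v)=\min\{t\in\mathbb Z:v-t\mathbf 1\in\mathcal D\}$ is almost surely finite. By the definition and the allowed steps, $\lambda$ is nondecreasing and
$$\lambda(v+\mathbf 1)=\lambda(v)+1,\qquad\lambda(v+(d+1)e_i)\ge\lambda(v)+1.\tag{11}$$
In particular, $|\lambda(v)-\lambda(w)|\le\|v-w\|_\infty$. An index with $\lambda(v)=0$ is not bad, so every brick with $0\le\lambda\le3$ is good. For a site $x\in B(v)$, write $\hat\lambda(x)=\lambda(v)$.

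### 7.3 The wall

Define $Z=Z^-\cap Z^+$, where
$$Z^-=\{x:x\le a(w)\text{ for some }w\text{ with }\lambda(w)=3\},$$
$$Z^+=\{x:x\ge b(v)\text{ for some }v\text{ with }\lambda(v)=0\}.$$
By (11),
$$\{\hat\lambda\le2\}\subset Z^-\subset\{\hat\lambda\le3\},\qquad\{\hat\lambda\ge1\}\subset Z^+\subset\{\hat\lambda\ge0\}.$$
So $Z$ lies in good bricks, and $A\cap Z$ is sparse. By Lemma 17, $\langle A\cap Z\rangle$ contains no site on or adjacent to the cross of a clear site.

The *spikes* are the segments from $a(w)$ to $u(w)$ for $\lambda(w)=3$, and from $u(v)$ to $b(v)$ for $\lambda(v)=0$.

Let $x\in Z$. If some $x+e_i\notin Z$, then $\hat\lambda(x)\ge2$. If some $x-e_i\notin Z$, then $\hat\lambda(x)\le1$. So the neighbours of $x$ outside $Z$ are all upper neighbours or all lower neighbours.

Suppose that $x+e_i\notin Z$ for all $i\ne j$, and choose $w$ with $\lambda(w)=3$ and $x\le a(w)$. Then $x=a(w)-se_j$ for some $s\ge0$. By (11) and $\hat\lambda(x)\ge2$, we have $s<2(d+1)N_j$. If also $x+e_j\notin Z$, then $s=0$. Lower neighbours are symmetric. We conclude:

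(∗∗) A site of $Z$ with $d-1$ neighbours outside $Z$ lies on the cross of a clear site. A site of $Z$ with $d$ such neighbours lies on a spike. No site of $Z$ has more.

**Lemma 18.** *No site of a spike is ever occupied, and $O\cap Z\subset\langle A\cap Z\rangle$.*

*Proof.* Both statements hold at time $0$, since spikes lie on crosses of clear sites. Assume that they hold at time $t$.

Take an open site of the spike from $a(w)$ to $u(w)$. Each of its two neighbours in direction $e_1$ lies on the spike or equals $a(w)-e_1$. The latter site lies in $Z$ and on the cross of $a(w)$. So neither neighbour is occupied, and the modified rule with threshold $d$ cannot occupy the site. The other spikes are symmetric.

Now suppose $x\in Z$ becomes occupied at time $t+1$. It has at least $d$ occupied neighbours, and it is not on a spike. If exactly $d-1$ of its neighbours were outside $Z$, then by (∗∗) it would lie on the cross of a clear site and have a neighbour in $\langle A\cap Z\rangle$. This is impossible. So at most $d-2$ of its neighbours are outside $Z$, and at least two lie in $\langle A\cap Z\rangle$. Hence $x\in\langle A\cap Z\rangle$. ∎

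### 7.4 Conclusion

A path from $\{\hat\lambda\le0\}$ to $\{\hat\lambda\ge3\}$ contains a subpath in $\{1\le\hat\lambda\le2\}\subset Z$ of diameter at least $N_1$. By Lemmas 17 and 18, for small $p$ no such path lies in $O$.

Let $\mathcal C_0$ be the component of the origin in $O$, taken to be empty if $0\notin O$. We have $\hat\lambda(0)\le0$. So if $\mathcal C_0$ meets $B(v)$, then $\lambda(v)\le2$, that is, $v-2\cdot\mathbf 1\in\mathcal D$. By (10), this has probability at most $2^{2d-h(v)}$. Sum over $v\ge0$, and use the reflection symmetry of the model for the other orthants. We obtain
$$\mathbb P\big(\mathcal C_0\text{ has a site at distance at least }t\ell/p\text{ from }0\big)\le2^d\sum_{v\ge0,\ h(v)\ge t-1}2^{2d-h(v)}\le Ce^{-t/2}.$$
Letting $t\to\infty$ gives $\theta=0$.

Finally take $t=\ell$. With high probability $\mathcal C_0$ lies in the cube $\Lambda$ of radius $\ell^2/p$ about the origin. In that case $\mathcal C_0\subset\langle A\cap\Lambda\rangle$, because every non-seed site of $\mathcal C_0$ has at least two neighbours in $\mathcal C_0$ that were occupied earlier. With high probability $A\cap\Lambda$ is sparse and has no site within distance $2d$ of the origin. Lemma 17 then gives $0\notin O$. Hence $\phi\to0$. ∎
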